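# Unsupervised linear discrimination is as hard as tensor PCA: optimal polynomial-time rates for Gaussian mixtures with unknown covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many observations a polynomial-time method needs to learn a weakly separated Gaussian mixture with an unknown common covariance in dimension $p$.

Consider two groups at polynomially small squared Mahalanobis distance $\tau\le p^{-1/2}$. Recovering Fisher's discriminant direction without labels takes $p^{3/2}/\tau^3$ observations for unequal weights and $p^2/\tau^4$ for equal weights. Unrestricted estimators need only $p/\tau^3$ and $p/\tau^4$. For $k$ groups and polynomial sample sizes $n\ge p^{2k}$, the optimal polynomial-time rates are $(p^k/n)^{1/2}$ for the density and $(p^k/n)^{1/(4k)}$ for the mixing measure. All of these hold up to factors $p^{o(1)}$.

The upper bounds are unconditional. The lower bounds apply to every polynomial-time algorithm and follow from a new reduction from tensor PCA. We also give a converse reduction, and we derive the required hardness of tensor PCA from the bipartite planted clique conjecture.

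## 1. Introduction

Let
$$X\sim\alpha_1N(\mu_1,\Sigma)+\alpha_2N(\mu_2,\Sigma),\qquad \theta=\Sigma^{-1}(\mu_2-\mu_1),\qquad \tau=\theta^\top\Sigma\theta. \tag{1}$$
The direction of $\theta$ can be estimated without labels, using skewness or kurtosis. Radojičić, Nordhausen and Virta [1] compare several such estimators in fixed dimension, and ask what happens for growing dimension, for fourth moments, and for more groups. We study what the best computable estimator can achieve in these settings.

### Previous results

Fix $k\ge2$ and $R\ge2$. Let $\mathcal M_{k,p}$ be the class of laws $\Gamma*N(0,\Sigma)$ on $\mathbb R^p$, where $\Gamma$ has at most $k$ atoms in the ball of radius $R$ and $R^{-1}I\preceq\Sigma\preceq RI$.

*Statistical rates.* When $\Sigma$ is known, the minimax rates for both $\Gamma$ and the density are attained in polynomial time (Doss, Wu, Yang and Zhou [2]; He and Cheng [3]). When $\Sigma$ is unknown, the total variation rate is $(p^2/n)^{1/2}$ up to logarithms [4]. Bui [5] recently proved that the Wasserstein rate for $\Gamma$ is $(p/n)^{1/(4k)}$. That estimator searches exponentially many directions, and [5] leaves efficient attainment open.

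*Algorithms.* Polynomial-time learnability for fixed $k$, with large exponents, is due to Moitra and Valiant [6]. For two balanced, well-separated groups, Davis, Díaz and Wang [7] show that $\tilde O(p)$ observations suffice statistically and $\tilde O(p^2)$ suffice in polynomial time. They conjecture that this gap is real.

*Lower bounds.* Such gaps have been proved for restricted classes of algorithms: statistical queries [8], sums of squares [7], and low-degree or memory-bounded methods [9]. This kind of evidence can mislead, since lattice reduction beats it in the noiseless version of the problem [10]. Reductions from lattice problems cover all efficient algorithms, but need at least $(\log p)^{1/2+\varepsilon}$ components [11]. Reductions from planted clique cover mixtures with sparsity constraints [12]. To my knowledge, no reduction has established a gap for a fixed number of components with fixed weights and no sparsity constraint.

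### The hypothesis

Algorithms are randomized. As usual in this area, they use real arithmetic, Gaussian sampling and standard matrix decompositions. A test *works* if the sum of its two error probabilities is at most $1-c$, for some $c>0$ and all large dimensions. The letter $W$ denotes a tensor with independent $N(0,1)$ entries.

**Hypothesis TP($D$).** For every $\delta>0$, no polynomial-time test works between $W$ and $d^{D/4-\delta}v^{\otimes D}+W$, where $v$ is uniform on the unit sphere of $\mathbb R^d$.

We write **TP** for the assertion that TP($D$) holds for all $D\ge3$. This is the standard tensor PCA conjecture. It follows from conjectures on hypergraph planted clique [12] and on noisy XOR [13]. Proposition 5 below derives it from a conjecture about graphs.

### New results

In model (1), say that an estimator $\hat\theta$ *succeeds* if
$$|\operatorname{Corr}(\hat\theta^\top X,\theta^\top X)|\ge0.9$$
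with probability at least $0.9$, for all large $p$ and all $\mu_1,\mu_2,\Sigma$ with the given $\tau$. The correlation is taken over a fresh $X$.

**Theorem 1 (discriminant direction).** Fix $\alpha_1\in(0,1)$. Let $r=3$ if $\alpha_1\ne1/2$ and $r=4$ otherwise. Let $\tau=p^{-a}$ with $a>1/r$, and let $n=\lfloor p^s\rfloor$.

1. Some estimator succeeds if $s>ra+1$. None succeeds if $s<ra+1$.
2. A polynomial-time estimator succeeds if $s>ra+r/2$.
3. Under TP, no polynomial-time estimator succeeds if $s<ra+r\min(a,1/2)$.

Thus there is a polynomial gap for every $a>1/r$, and the computational exponent is exact for every $a\ge1/2$. Parts 1 and 2 use familiar methods. Part 3 is the new assertion.

**Theorem 2 ($k$ groups).**

1. For all $p\ge2$ and $n\ge3$, a polynomial-time estimator outputs a mixture $\hat P=\hat\Gamma*N(0,\hat\Sigma)$ with at most $k$ components such that, for every $P\in\mathcal M_{k,p}$, with probability at least $0.9$,
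$$\mathrm{TV}(\hat P,P)\le\eta,\qquad W_1(\hat\Gamma,\Gamma)\le\eta^{1/(2k)},\qquad \eta=C(\log n)^C\sqrt{p^k/n}.$$
Here $C$ depends only on $k$ and $R$.
2. Assume TP. Fix $s,\varepsilon>0$, let $n=\lfloor p^s\rfloor$, and put
$$\eta_*=\sqrt{\min(p^k,\sqrt n)/n}.$$
No polynomial-time estimator achieves either $\mathrm{TV}\le p^{-\varepsilon}\eta_*$ or $W_1\le p^{-\varepsilon}\eta_*^{1/(2k)}$ with probability $0.9$, uniformly on $\mathcal M_{k,p}$ for all large $p$. The density estimate may be any density that can be evaluated in polynomial time.

The two parts match for $n\ge p^{2k}$. Under TP, part 2 answers the question in [5] negatively whenever $s>2$. For $k\ge3$ and $s>4$, it shows that density estimation also has a gap. Neither gap exists when $\Sigma$ is known.

Both lower bounds come from one general theorem. Let $\xi$ be a fixed bounded random variable with mean $0$ and variance $1$. Let $r=r(\xi)$ be the least $j\ge3$ for which its $j$th cumulant is nonzero. Write $\gamma_p=N(0,I_p)$. For a unit vector $v$, let $P_{v,\rho}$ be the law of
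$$\rho\,\xi v+(I-\rho^2vv^\top)^{1/2}Z,\qquad Z\sim\gamma_p .$$
This mixture is *isotropic*: it has mean $0$ and covariance $I$.

**Theorem 3 (hardness).** Assume TP. Let $a>0$, $\rho^2\asymp p^{-a}$ and $n=\lfloor p^s\rfloor$, where
$$0<s<ra+r\min(a,1/2).$$
Let $v$ be uniform on the sphere. Even when $\rho$ and the law of $\xi$ are known:

1. no polynomial-time test works between $\gamma_p^{\otimes n}$ and $P_{v,\rho}^{\otimes n}$;
2. for no $c>0$ does a polynomial-time algorithm, given $P_{v,\rho}^{\otimes n}$, find a unit vector $\hat v$ with $|\langle\hat v,v\rangle|\ge c$ with probability at least $c$ for all large $p$.

**Theorem 4 (equivalence).** Let $n\le p^{O(1)}$, $\rho\le p^{-r}$ and $\lambda=\sqrt n\,\rho^r\in[1,p^{r/4}]$. There are a constant $c(\xi)>0$ and polynomial-time maps
$$2\lambda(\log p)^2\,v^{\otimes r}+W\ \longrightarrow\ P_{v,\rho}^{\otimes n}\ \longrightarrow\ c(\xi)\lambda\,v^{\otimes r}+W$$
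with total variation error $o(1)$, uniformly in $v$. The same maps send $W\to\gamma_p^{\otimes n}\to W$, with error $o(1)$.

At small separation, the standardized problem of [1] is therefore order-3 tensor PCA, up to logarithmic factors in the signal. The balanced problem is order-4 tensor PCA in the same sense. Theorem 4 also shows that an assumption of this kind is necessary: the conclusion of Theorem 3(1) for $\xi$ implies TP($r(\xi)$).

The *bipartite planted clique conjecture* [12] concerns a uniformly random $N\times d$ zero-one matrix, with $N$ and $d$ polynomially related. It says that no polynomial-time test works for detecting a uniformly placed $K_1\times K_2$ all-ones submatrix when $K_1=o(\sqrt N)$ and $K_2=o(\sqrt d)$.

**Proposition 5.** The bipartite planted clique conjecture implies TP.

**Scope.** The hard instances have polynomially small separation, as do the instances that determine the minimax rate in [5] at these sample sizes. The conjecture of [7] concerns $\tau\to\infty$ and is not settled here. The bounds of Theorem 2 do not match when $n$ is polynomially smaller than $p^{2k}$.

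## 2. Preliminaries

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_q$ for the $L^q(\gamma)$ norm. Constants $C,c>0$ depend only on fixed parameters. A quantity is *negligible* if it is smaller than every inverse power of the dimension.

Let $h_j$ be the orthonormal Hermite polynomials. Define symmetric tensors $H_j(x)$ by
$$e^{\langle z,x\rangle-\langle z,z\rangle/2}=\sum_{j\ge0}\frac{\langle H_j(x),z^{\otimes j}\rangle}{\sqrt{j!}}.$$
We use three standard facts.

**(H1)** For unit $v$, $\langle H_j(x),v^{\otimes j}\rangle=h_j(\langle v,x\rangle)$. Under $\gamma_p$, the $H_j$ with $j\ge1$ are centered and mutually uncorrelated. The covariance of $H_j$ is the orthogonal projection onto symmetric tensors. Also $|H_j(x)|\le C_j(|x|^2+p)^{j/2}$.

**(H2)** The tensor $\sqrt{j!}\,\mathbb EH_j(X)$ is the sum, over set partitions of $\{1,\dots,j\}$, of tensor products with one factor for each block. A block of size one gives $\mathbb EX$. A block of size two gives $\operatorname{Cov}X-I$. A larger block gives the corresponding cumulant tensor. This is the moment-cumulant formula applied to the generating function.

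**(H3)** If $P$ has density $L$ with respect to $\gamma_p$ and $F$ is a polynomial of degree at most $j$, then
$$|\mathbb E_PF^2-\mathbb E_\gamma F^2|\le\|L-1\|_2\|F\|_4^2\le3^j\|L-1\|_2\|F\|_2^2 .$$
The last step is Gaussian hypercontractivity.

The identity $\mathbb Eh_j(\rho t+\sqrt{1-\rho^2}Z)=\rho^jh_j(t)$ gives
$$\frac{dP_{v,\rho}}{d\gamma_p}(x)=f(\langle v,x\rangle),\qquad f=1+\sum_{j\ge r}c_j\rho^jh_j,\qquad c_j=\mathbb Eh_j(\xi). \tag{2}$$
Here $c_r\ne0$. Cramér's inequality $|h_j(t)|\le Ce^{t^2/4}$ gives $\sup_j|c_j|<\infty$.

A Gaussian observation $T\sim N(\vartheta,I)$ can be *cloned* into $M$ independent observations $N(\vartheta/\sqrt M,I)$ [12]. To do so, append $M-1$ independent noise vectors and apply an orthogonal $M\times M$ matrix with constant first column. Its signal can also be reduced by any known factor, by adding noise and rescaling.

## 3. From tensors to mixtures

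Contracting a spiked tensor with $H_j(x)$ gives a noisy value of $h_j(\langle v,x\rangle)$. We reuse the same tensor at many random points $x$. The resulting errors are correlated, but their covariance is known, so added noise makes them exactly independent. We then keep each point with a probability that depends on its noisy value. The passage from regression to density estimation is in the spirit of Nussbaum's asymptotic equivalence [14].

**Proposition 6.** Fix $J\ge r$. Suppose that $n\le d^{O(1)}$, that $\rho\le d^{-c}$ for some $c>0$, and that the known numbers $\lambda_j>0$ satisfy
$$n\rho^{2J+2}\to0,\qquad \lambda_j^2\ge(n+d^j)\rho^{2j}(\log d)^4\quad(r\le j\le J). \tag{3}$$
Then a polynomial-time map sends independent tensors $T_j=\lambda_jv^{\otimes j}+W_j$, $r\le j\le J$, over $\mathbb R^d$ to $P_{v,\rho}^{\otimes n}$. It sends pure noise to $\gamma_d^{\otimes n}$. Both total variation errors are $o(1)$, uniformly in $v$.

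*Proof.* Put $\Lambda=\log d$, $N=3n+d$, and
$$g=\sum_{j=r}^Jc_j\rho^jh_j,\qquad a_j=\frac{\Lambda c_j\rho^j}{\lambda_j},\qquad \phi(x)=\bigoplus_{j=r}^Ja_jH_j(x).$$
Stack the tensors into one vector $T\sim N(\vartheta,I)$. By (H1),
$$\langle\phi(x),\vartheta\rangle=\Lambda g(\langle v,x\rangle).$$

*Step 1: the design.* Draw $x_1,\dots,x_N$ independently from $\gamma_d$, and let $\Phi$ have rows $\phi(x_i)$. We claim that $\|\Phi\|\le1$ with probability $1-o(1)$.

By (3), $a_j^2\le C/((n+d^j)\Lambda^2)$. Hence (H1) gives
$$N\|\mathbb E\phi\phi^\top\|\le C\Lambda^{-2},\qquad |\phi(x)|^2\le C\Lambda^{-2}\ \text{ when }|x|^2\le2d .$$
All the $x_i$ satisfy $|x_i|^2\le2d$ except with negligible probability.

The matrix Chernoff inequality [15] applies to independent positive semidefinite $m\times m$ matrices of norm at most $b$ whose expected sum has norm at most $\mu<1/e$. It says that their sum has norm above $1$ with probability at most $m(e\mu)^{1/b}$. Apply it to $\phi(x_i)\phi(x_i)^\top\mathbf 1\{|x_i|^2\le2d\}$. Since $m=d^{O(1)}$ and $b,\mu=O(\Lambda^{-2})$, the claim follows.

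*Step 2: independent responses.* If $\|\Phi\|\le1$, draw $Z\sim\gamma_N$ and set
$$y=\Phi T+(I-\Phi\Phi^\top)^{1/2}Z.$$
Given the design, $y\sim N(\Phi\vartheta,I_N)$ exactly. If $\|\Phi\|>1$, output anything. At a total variation cost $o(1)$, the pairs $(x_i,y_i)$ are thus independent, with
$$x_i\sim\gamma_d,\qquad y_i\mid x_i\sim N\big(\Lambda g(\langle v,x_i\rangle),1\big).$$

*Step 3: thinning.* Let $[t]$ denote $t$ clipped to $[-1,1]$. Keep $x_i$ with probability $(1+[y_i/\Lambda])/2$, and output the first $n$ points kept. Given $x_i$, the probability of keeping it is $q(\langle v,x_i\rangle)/2$, where
$$q(t)=1+\mathbb E\,[\,g(t)+Z_1/\Lambda\,]\in[0,2].$$

Let $G=\{t:|g(t)|\le1/2\}$. Since $|g(t)|\le C\rho(1+|t|)^J$, the measure $\gamma_1(G^c)$ is negligible. On $G$,
$$|q-1-g|\le\mathbb E(|Z_1|/\Lambda-1/2)_+,$$
which is negligible too. Since $\|g\|_4=O(1)$, Cauchy-Schwarz on $G^c$ shows that $\|q-1-g\|_2$ is negligible.

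In particular, $\int q\,d\gamma_1$ is negligibly far from $1$. So at least $n$ points are kept with probability $1-o(1)$. The kept points are independent, with density $\bar q(\langle v,x\rangle)$ relative to $\gamma_d$, where $\bar q=q/\int q\,d\gamma_1$.

On $G$ we have $\bar q\ge1/3$ for large $d$. By (2),
$$\int(\sqrt{\bar q}-\sqrt f)^2d\gamma_1\le3\|\bar q-f\|_2^2+\int_{G^c}(\bar q+f)\,d\gamma_1\le C\rho^{2J+2}+\text{negligible}.$$
Squared Hellinger distance is subadditive over products, and $n\rho^{2J+2}\to0$. This proves the planted case.

For pure noise, the $y_i$ are independent of the $x_i$. The kept points are then standard Gaussian. ∎

Proposition 6 needs tensors of several orders with the same spike. One tensor of high odd order supplies them all. Related order-reducing maps appear in [13].

**Lemma 7.** Let $D\ge2J+1$ be odd and let $\delta>0$. A polynomial-time map sends $d^{D/4-\delta}v^{\otimes D}+W$ to independent tensors $\lambda_jv^{\otimes j}+W_j$, $1\le j\le J$, with known
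$$\lambda_j\ge d^{j/4-2\delta}/(2J).$$
The total variation error is $o(1)$, uniformly in $v$. Pure noise is sent to pure noise.

*Proof.* Make $M=2J$ clones, and use separate clones for each $j$.

The normalized partial trace $T\mapsto d^{-1/2}\sum_iT(e_i,e_i,\cdot)$ lowers the order by two. It divides the signal by $\sqrt d$ and keeps the noise standard. One clone therefore gives a tensor of any odd order $m\le D$, with signal
$$\ell_m=d^{m/4-\delta}/\sqrt M.$$
This handles odd $j$.

For even $j$, put $m=D-j$, which is odd and larger than $j$. From one clone obtain $B=\ell_mv^{\otimes m}+W'$. Contract the last $m$ indices of a second clone with $B/|B|$. The result is
$$\ell_D\frac{\langle B,v^{\otimes m}\rangle}{|B|}\,v^{\otimes j}+W'',$$
where $W''$ is standard and independent of $B$.

We have $\langle B,v^{\otimes m}\rangle=\ell_m+O_P(1)$. Since $\ell_m^2\le d^{m/2}$, we also have $|B|^2=d^m+O_P(d^{m/2})$. The coefficient of $v^{\otimes j}$ is therefore
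$$\ell_Dd^{-m/2}(\ell_m+O_P(1))=d^{j/4-2\delta}/M+O_P(d^{(j-m)/4-\delta}).$$
The error tends to zero in probability. Finally, $\mathrm{TV}(N(x,I),N(x',I))\le\min(1,|x-x'|)$, so removing the error costs $o(1)$. With no signal, all these operations return independent standard noise. ∎

**Proof of Theorem 3.** The assumption on $s$ lets us choose $\nu$ with
$$0<\nu<\min(2a,1),\qquad s-ra<r\nu/2.$$
Given a source dimension $d$, put $p=\lceil d^{1/\nu}\rceil$. For a small enough fixed $\delta\in(0,1/2)$ and all large $d$,
$$\rho^2\le d^{-1/2-2\delta},\qquad n\rho^{2r}\le d^{r/2-5\delta}.$$
It follows that $(n+d^j)\rho^{2j}\le2d^{j/2-5\delta}$ for every $j\ge r$.

Choose $J\ge r$ with $a(J+1)>s$, and let $D=2J+1$. The signals from Lemma 7 then satisfy (3). So Proposition 6 turns an instance of TP($D$) into $n$ samples from $P_{v,\rho}$ or from $\gamma_d$, with error $o(1)$.

Append $p-d$ independent Gaussian coordinates to each sample, and apply one Haar-random rotation to all samples. This produces the two hypotheses of part 1. A test that works for them would contradict TP($D$).

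For part 2, first split off one extra clone $T'$. This changes the signals only by constant factors. Run the supposed estimator on the output of the reduction. Undo the rotation, and let $u$ consist of the first $d$ coordinates of the estimate. Under the null, $\langle T',u^{\otimes D}\rangle=O_P(1)$. Under the alternative, its absolute value is at least a constant times $d^{D/4-\delta}\to\infty$ with probability at least $c-o(1)$. Thresholding gives a test that works. ∎

## 4. From samples to tensors

**Lemma 8.** Let $V_1,\dots,V_n$ be i.i.d. in a Euclidean space, with mean $m$ and covariance $\Omega$. Let $Z$ be an independent standard Gaussian vector. Then, for an absolute constant $C$,
$$\mathrm{TV}\Big(n^{-1/2}\sum_iV_i+Z,\ N(\sqrt n\,m,2I)\Big)\le C\Big(\frac{\mathbb E|V_1-m|^3}{\sqrt n}+|\Omega-I|\Big).$$

*Proof.* For a Borel set $A$, put $F(u)=\mathbb P(u+Z\in A)$. Its third derivative in a unit direction $e$ is $\sqrt6\,\mathbb E[\mathbf 1_A(u+Z)h_3(\langle e,Z\rangle)]$. This is at most $\sqrt6$ in absolute value.

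Following Lindeberg, replace the $V_i$ one at a time by Gaussian vectors $G_i$ with the same mean and covariance. We have
$$\mathbb E|G_i-m|^3\le C(\operatorname{tr}\Omega)^{3/2}\le C\,\mathbb E|V_1-m|^3.$$
By Taylor's theorem, each replacement changes the expectation of $F$ by at most $Cn^{-3/2}\mathbb E|V_1-m|^3$. The final covariance is $\Omega+I$. Replacing it by $2I$ costs at most $C|\Omega-I|$, by the Gaussian Kullback-Leibler formula and Pinsker's inequality. ∎

We apply the lemma to $V_i=H_j(X_i)$ in the space of symmetric tensors. We then divide by $\sqrt2$ and add standard noise on the orthogonal complement of that space. When the bound tends to zero, the output is within $o(1)$ of
$$\sqrt{n/2}\;\mathbb EH_j(X)+W. \tag{4}$$

**Proof of Theorem 4.** We have $n\ge\rho^{-2r}\ge p^{2r^2}$ and $n\rho^{2r+2}=\lambda^2\rho^2\to0$. Proposition 6, with $d=p$ and $J=r$, gives the first map.

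For the second map take $j=r$. By (2), $\mathbb EH_r(X)=c_r\rho^rv^{\otimes r}$ and $\|f-1\|_2\le C\rho^r$. By (H3), $\|\Omega-I\|\le C\rho^r$, so
$$|\Omega-I|\le Cp^{r/2}\rho^r\to0.$$
By (H1), $\mathbb E|H_r(X)|^3\le Cp^{3r/2}=o(\sqrt n)$. Multiplying (4) by the sign of $c_r$ proves the claim, with $c(\xi)=|c_r|/\sqrt2$. The null case is the same argument with $f=1$. ∎

**Proof of Proposition 5.** Fix $D$. Take
$$N=d^{4D},\qquad K_1=\lfloor\sqrt N/\log d\rfloor,\qquad K_2=\lfloor\sqrt d/\log d\rfloor.$$
Keep the first $n=\lfloor N/\log d\rfloor$ rows. Sampling $n$ times with and without replacement from a two-colored urn of size $N$ gives laws within $O(n/N)$ in total variation [16]. So we may assume that rows are planted independently, with probability $\pi=K_1/N$.

Next we make the entries Gaussian, as in Ma and Wu [17]. Put $\mu=1/\log d$, and let $\varphi_\mu$ be the $N(\mu,1)$ density. Replace each $1$ by a draw from $\varphi_\mu$. Replace each $0$ by a draw from the density proportional to $(2\varphi_0-\varphi_\mu)_+$, obtained by rejection sampling from $\varphi_0$.

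The negative part of $2\varphi_0-\varphi_\mu$ is supported on $t>(\log2)/\mu$, so its mass is negligible. A fair bit thus becomes $N(0,1)$ up to negligible error. Under the alternative, the rows become independent copies of
$$X=Z+B\kappa v,\qquad B\sim\mathrm{Bernoulli}(\pi),\qquad \kappa=\mu\sqrt{K_2},$$
where $v$ is the normalized indicator of the planted columns. Under the null they become standard Gaussian.

Now $\mathbb EH_D(X)=\pi\kappa^Dv^{\otimes D}/\sqrt{D!}$. By (H1),
$$\mathbb E|H_D(X)|^3\le Cd^{3D/2}=o(\sqrt n),\qquad |\Omega-I|\le C\pi d^D\to0.$$
So (4) is a spiked tensor with signal $d^{D/4}/(\log d)^{O(1)}$, and under the null it is pure noise. Rotate it at random and reduce its signal to $d^{D/4-\delta}$. A test violating TP($D$) would now detect the planted submatrix. ∎

## 5. Optimal polynomial-time estimation for $k$ groups

Call $Y$ a *standardized mixture* if
$$Y=U+(I-B)^{1/2}Z,\qquad \mathbb EU=0,\qquad B=\operatorname{Cov}U,$$
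where $U$ has at most $k$ atoms, $|U|\le C_0$ and $\|B\|\le1-1/C_0$. Every law in $\mathcal M_{k,p}$ is an invertible affine image of such a law, with $C_0=C_0(R)$.

Let $V$ be the span of the atoms of $U$. Then $\dim V\le k-1$, and the density $L$ of $Y$ relative to $\gamma_p$ depends only on the projection $\Pi_Vx$. Hence
$$m_j:=\mathbb EH_j(Y)\in V^{\otimes j},\qquad m_1=m_2=0.$$

**Lemma 9 (whitening).** Let $X$ be an invertible affine image of a standardized mixture $Y_0$. Let $\hat\mu$ and $\hat C$ be the empirical mean and covariance of $n\ge Cp^2$ observations. For a fresh $X$, put $\hat Y=\hat C^{-1/2}(X-\hat\mu)$. With probability at least $1-1/(100p)$,
$$\hat Y=SY+b,\qquad |b|+\|S-I\|\le C\sqrt{p/n},$$
where $S$ is symmetric and $Y=OY_0$ for an orthogonal $O$. On this event, given the whitening sample, $\mathrm{TV}(\hat Y,Y)\le Cp/\sqrt n$, and the density of $\hat Y$ relative to $\gamma_p$ has $L^2$ norm at most $C$.

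*Proof.* Write $X=\mu+AY_0$. The vector $Y_0$ is isotropic and uniformly sub-Gaussian. With the stated probability, its empirical mean and its empirical covariance $\hat C_0$ are within $C\sqrt{p/n}$ of $0$ and $I$, in Euclidean and operator norm respectively [18].

The matrix $M=\hat C^{-1/2}A$ satisfies $M^\top M=\hat C_0^{-1}$. Its polar decomposition $M=SO$ gives the first claim.

Given $U$, both $Y$ and $\hat Y$ are Gaussian. Their means are bounded. Their covariances have spectrum in $[c,3/2]$ and lie within Frobenius distance $C$ of $I$. Their means and covariances differ by $O(p/\sqrt n)$ in Euclidean and Frobenius norm. Pinsker's inequality and convexity give the total variation bound.

For $\sigma^2<2$, the density of $N(m,\sigma^2)$ relative to $\gamma_1$ has squared $L^2$ norm
$$\big(1-(1-\sigma^2)^2\big)^{-1/2}e^{m^2/(2-\sigma^2)}.$$
Multiply over an eigenbasis and average over $U$ to obtain the last claim. ∎

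The next lemma shows that the first $2k$ Hermite moments control all the non-Gaussian structure in a given direction. The bound is linear, and it needs neither separation nor a minimum weight.

**Lemma 10 (rigidity).** Let $Y$ be a standardized mixture and $E$ a subspace. Suppose that $|m_j(u,\cdot)|\le\epsilon$ for all unit $u\perp E$ and all $1\le j\le2k$. Then
$$\mathrm{TV}\big(\mathcal L(Y),\ \mathcal L(\Pi_EY)\otimes\gamma_{E^\perp}\big)\le C\epsilon .$$

*Proof.* Fix a unit vector $u\perp E$. We first show that $\|\partial_uL\|_2\le C\epsilon$. Replacing $u$ by $\Pi_Vu$, we may work in $V\cong\mathbb R^q$, where $q\le k-1$. The case $q=0$ is trivial.

Extend $\langle\cdot,\cdot\rangle$ bilinearly to $\mathbb C^q$. The Bargmann transform
$$\mathcal BF(z)=\mathbb E_\gamma\big[F(x)e^{\langle z,x\rangle-\langle z,z\rangle/2}\big]$$
sends the orthonormal Hermite basis to the monomials $z^\beta/\sqrt{\beta!}$. It is therefore an isometry into $L^2(\mathbb C^q,\pi^{-q}e^{-|z|^2}dz)$. Gaussian integration by parts shows that it commutes with $\partial_u$.

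Let $U$ have atoms $x_i$ with weights $w_i$, $1\le i\le k$, allowing zero weights. Then
$$G(z):=\mathcal BL(z)=\sum_j\frac{\langle m_j,z^{\otimes j}\rangle}{\sqrt{j!}}=e^{-\langle z,Bz\rangle/2}\sum_iw_ie^{\langle z,x_i\rangle}.$$
For a unit vector $\zeta\in\mathbb C^q$ and real $t$, define
$$\psi(t)=e^{t^2\langle\zeta,B\zeta\rangle/2}\,(\partial_uG)(t\zeta)=\sum_iw_i\big(\langle u,x_i\rangle-t\langle u,B\zeta\rangle\big)e^{t\langle\zeta,x_i\rangle}.$$

By the first expression, the derivatives $\psi(0),\dots,\psi^{(2k-1)}(0)$ are bounded linear combinations of the numbers $\langle m_j(u,\cdot),\zeta^{\otimes(j-1)}\rangle$ with $j\le2k$. They are thus $O(\epsilon)$.

By the second expression,
$$\prod_{i=1}^k\Big(\frac d{dt}-\langle\zeta,x_i\rangle\Big)^2\psi=0.$$
This is a monic linear differential equation of order $2k$ with bounded coefficients. Grönwall's inequality gives $|\psi(t)|\le C\epsilon e^{Ct}$ for $t\ge0$. Therefore
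$$\|\partial_uL\|_2^2\le C\epsilon^2\int_{\mathbb C^q}e^{2C|z|-(1-\|B\|)|z|^2}dz\le C\epsilon^2 .$$

Choose an orthonormal basis of $E^\perp$ in which all but at most $k-1$ vectors are orthogonal to $V$. Summing over this basis gives $\mathbb E_\gamma|\Pi_{E^\perp}\nabla L|^2\le C\epsilon^2$. The Gaussian Poincaré inequality in the $E^\perp$ variables now yields
$$\big\|L-\mathbb E_\gamma[L\mid\Pi_Ex]\big\|_2\le C\epsilon.$$
The conditional expectation is the density of $\mathcal L(\Pi_EY)\otimes\gamma_{E^\perp}$. ∎

**Proof of Theorem 2(1).** As in [2, 3], we project onto a subspace of bounded dimension and fit a mixture there.

If $n\le Cp^k$, output $(\delta_0,I)$. The bounds are then trivial after enlarging the constant in $\eta$. Otherwise, split the sample into three equal parts and whiten with the first part. Condition on the event of Lemma 9, and put
$$\eta_0=(\log n)^{k+1}\sqrt{p^k/n}.$$

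*Step 1: moments.* For $3\le j\le2k$, let $\hat m_j$ be the average of $H_j(\hat Y)$ over the second part. By (H2) and Lemma 9,
$$|\mathbb EH_j(\hat Y)-m_j|\le Cp/\sqrt n\le C\eta_0.$$

Reshape $H_j(\hat Y)$ as a $p^{\lfloor j/2\rfloor}\times p^{\lceil j/2\rceil}$ matrix $A$. By (H1), (H3) and Lemma 9, every unit linear functional of $A$ has second moment at most $C$. Summing over rows or columns gives
$$\|\mathbb EAA^\top\|,\ \|\mathbb EA^\top A\|\le Cp^k.$$
By (H1) and Gaussian tails, $\mathbb E\max_i\|A_i\|^2\le C(p+\log n)^{2k}$.

For independent centered $d_1\times d_2$ matrices $D_i$, the matrix Rosenthal inequality [19] states that
$$\mathbb E\Big\|\sum_iD_i\Big\|\le C\sigma\sqrt\ell+C\ell\big(\mathbb E\max_i\|D_i\|^2\big)^{1/2}.$$
Here $\ell=\log(d_1+d_2)$, and $\sigma^2$ is the larger of $\|\sum\mathbb ED_iD_i^\top\|$ and $\|\sum\mathbb ED_i^\top D_i\|$. Since $n\ge p^k$, Markov's inequality shows that, with probability $0.99$, every reshaped $\hat m_j-m_j$ has operator norm at most $C\eta_0$.

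*Step 2: the subspace.* The reshaped $m_j$ has rank at most $k^k$. Let $\tilde m_j$ be the best rank-$k^k$ approximation of the reshaped $\hat m_j$. Then $\tilde m_j-m_j$ has bounded rank and operator norm $O(\eta_0)$. Hence $|\tilde m_j-m_j|\le C\eta_0$.

Now reshape $\tilde m_j$ as a $p\times p^{j-1}$ matrix. Let $E_j$ be the span of its top $\min(k-1,p)$ left singular vectors. By the optimality of this subspace,
$$|\Pi_{E_j^\perp}\tilde m_j|\le|\Pi_{V^\perp}\tilde m_j|\le C\eta_0.$$
So $|\Pi_{E_j^\perp}m_j|\le C\eta_0$. The space $E=\sum_jE_j$ has dimension at most $2k^2$ and satisfies the hypothesis of Lemma 10 with $\epsilon=C\eta_0$. Together with Lemma 9, this gives
$$\mathrm{TV}\big(\mathcal L(\hat Y),\ \mathcal L(\Pi_E\hat Y)\otimes\gamma_{E^\perp}\big)\le C\eta_0. \tag{5}$$

*Step 3: the fit.* The law of $\Pi_E\hat Y$ is a mixture with at most $k$ components and a common covariance, in bounded dimension. Its means are bounded, and its covariance has spectrum in $[c,3/2]$. A parameter grid gives $n^{O(1)}$ candidate mixtures, one of which is within $O(1/n)$ of it in total variation.

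Given $M$ explicit candidates, one of them $\epsilon$-close to the truth, a Scheffé tournament finds an $O(\epsilon)$-close candidate with probability $0.99$. It uses $O(\epsilon^{-2}\log M)$ observations and polynomial time [20]. Run it on the third part of the sample, with $\epsilon=C\sqrt{\log n/n}$.

Take the product of the winner with $\gamma_{E^\perp}$ and undo the whitening. By (5), the result $\hat P$ satisfies $\mathrm{TV}(\hat P,P)\le C\eta_0$. It lies in $\mathcal M_{k,p}$ with a larger constant $R$. The total failure probability is below $0.1$.

*Step 4: the mixing measure.* We use the following known inequality: for two laws in such a class,
$$W_1(\hat\Gamma,\Gamma)\le C\Big(\max_{j\le2k}\ \sup_{|u|=1}\big|\mathbb E_{\hat P}\langle u,X\rangle^j-\mathbb E_P\langle u,X\rangle^j\big|\Big)^{1/(2k)},$$
with $C$ independent of $p$. It combines [21, Proposition 3] with [2, Lemma 3.1], and is stated in this form in [5, Section 3].

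All the projections are uniformly sub-Gaussian. Truncating them at $C\sqrt{\log n}$ bounds each moment difference by $C(\log n)^k\eta_0+C/n$. This proves the $W_1$ bound. ∎

**Proof of Theorem 2(2).** Let $\xi$ have the $k$-point Gauss-Hermite quadrature law, as in [5, 8, 21]. Its moments agree with those of $N(0,1)$ through order $2k-1$, but not at order $2k$. So $r=2k$.

Theorem 3 applies whenever
$$a>a_*:=\max\Big(\frac{s-k}{2k},\ \frac s{4k}\Big),$$
and $p^{-ka_*}\asymp\eta_*$. Take $\rho^2=p^{-a}$ with $a=a_*+\varepsilon/(2k)$.

For large $p$, both $\gamma_p$ and $P_{v,\rho}$ lie in $\mathcal M_{k,p}$. Their mixing measures are at $W_1$ distance
$$\rho\,\mathbb E|\xi|\gg p^{-\varepsilon}\eta_*^{1/(2k)}.$$
By (2), their total variation distance is
$$\tfrac12\|f-1\|_1\asymp\rho^{2k}\gg p^{-\varepsilon}\eta_*.$$

An estimator with either of the stated accuracies would therefore give a test that works. In the Wasserstein case, threshold $W_1(\hat\Gamma,\delta_0)=\int|x|\,d\hat\Gamma$. In the density case, threshold
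$$\mathrm{TV}(\hat P,\gamma_p)=\mathbb E_\gamma(1-d\hat P/d\gamma_p)_+,$$
which Monte Carlo estimates to accuracy $o(\rho^{2k})$ in polynomial time. Either test contradicts Theorem 3(1). ∎

## 6. Two groups: proof of Theorem 1

Let $\xi$ be the standardized group label. Its third cumulant vanishes exactly when $\alpha_1=1/2$, and its fourth cumulant is then $-2$. So $r(\xi)$ is the $r$ of the theorem.

As in the whitening theorem of [1], model (1) is an invertible affine image of $Y_0\sim P_{v,\rho}$, with
$$\rho^2=\frac{\alpha_1\alpha_2\tau}{1+\alpha_1\alpha_2\tau}\asymp p^{-a}.$$
Under this map, $\theta^\top X$ is an affine function of $\langle v,Y_0\rangle$. When $X=Y_0$, success means $|\langle\hat\theta,v\rangle|\ge0.9|\hat\theta|$.

**Lower bounds.** Part 3 follows at once from Theorem 3(2).

For the lower bound in part 1, take $e^{cp}$ unit vectors whose pairwise inner products are at most $1/2$ in absolute value. A unit vector has absolute inner product at least $0.9$ with at most one of them. By (2),
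$$\mathrm{KL}(P_{v,\rho}^{\otimes n}\,\|\,\gamma_p^{\otimes n})\le n\|f-1\|_2^2\le Cn\rho^{2r}.$$
This is $o(p)$ when $s<ra+1$, so Fano's inequality rules out success.

**Setup for the upper bounds.** In both upper bounds $s>ra+1>2$. Whiten with half of the sample. Lemma 9 gives $\hat Y=SY+b$ with $Y\sim P_{Ov,\rho}$. Put $w=SOv/|SOv|$.

It suffices to find a unit vector $u$ with $|\langle u,w\rangle|\to1$ in probability, and to return $\hat\theta=\hat C^{-1/2}u$. Indeed, the absolute correlation is then $|\langle Su,Ov\rangle|/|Su|\to1$.

By (H2),
$$\mathbb EH_r(\hat Y)=\pm\sigma w^{\otimes r}+\Delta,\qquad \sigma\asymp\rho^r=o(p^{-1/2}).$$
Here $\Delta$ is a bounded sum of tensor products, each with at least two factors from $\{b,\,S^2-I\}$. So $\Delta$ evaluated at unit vectors is $O(p/n)$. Its partial trace evaluated at unit vectors is $O(p^2/n)$.

By (H3) and Lemma 9, for every tensor $A$,
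$$\operatorname{Var}\langle H_r(\hat Y),A\rangle\le C|A|^2. \tag{6}$$

**Upper bound in part 1.** Take a $(1/p)$-net of the sphere, of size at most $(3p)^p$. At each net point $u$, estimate
$$\mathbb Eh_r(\langle u,\hat Y\rangle)=\pm\sigma\langle u,w\rangle^r+O(p/n)$$
by a median of $Cp\log p$ block means. By (6), Chebyshev's and Hoeffding's inequalities, and a union bound, all errors are $O(\sqrt{p\log p/n})=o(\sigma)$ with probability tending to one. The net point with the largest estimate in absolute value then satisfies $|\langle u,w\rangle|\to1$.

**Part 2.** We use partial traces and power iteration, as in tensor PCA algorithms [22, 23]. By discarding observations, we may assume
$$\sigma\sqrt n\asymp p^{r/4+\varepsilon},\qquad 0<\varepsilon<1/4.$$
Split the remaining sample into a large constant number of equal batches. Let $T_l$ be the average of $H_r(\hat Y)$ over batch $l$. For the unit iterates $u_l$ below, write $\omega_l=|\langle u_l,w\rangle|$. Each step uses a fresh batch, so (6) applies conditionally on the past. The symbol $\gtrsim$ refers to bounds in probability.

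*Case $r=3$.* Start from $u_0\propto\sum_iT_0(e_i,e_i,\cdot)$. Up to centering, this is the skewness vector used in [1].

The unnormalized vector is $\pm\sigma w$ plus an error. The error has norm $O_P(p/\sqrt n)$, and its component along $w$ is $O_P(\sqrt{p/n}+p^2/n)=o_P(\sigma)$. Hence $\omega_0\gtrsim p^{-1/4+\varepsilon}$.

Now iterate $u_l\propto T_l(u_{l-1},u_{l-1},\cdot)$. The signal is $\pm\sigma\omega_{l-1}^2w$. Since $n\ge p^2$, the error is $O_P(n^{-1/2})$ along $w$ and $O_P(\sqrt{p/n})$ in norm. While $\omega_{l-1}\gtrsim p^{-1/4}$, the signal dominates the error along $w$. Therefore
$$\omega_l\gtrsim\min(1,p^{1/4+\varepsilon}\omega_{l-1}^2)\gtrsim\min(1,p^{\varepsilon}\omega_{l-1}).$$

*Case $r=4$.* Start from a uniformly random $u_0$, so that $\omega_0\gtrsim p^{-1/2}$. Iterate
$$u_l\propto\sum_iT_l(e_i,e_i,u_{l-1},\cdot).$$
The signal is $\pm\sigma\omega_{l-1}w$. Here $n\ge p^3$ for large $p$, so the error is $O_P(\sqrt{p/n})$ along $w$ and $O_P(p/\sqrt n)$ in norm. While $\omega_{l-1}\gtrsim p^{-1/2}$, the signal again dominates the error along $w$. Therefore
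$$\omega_l\gtrsim\min(1,p^\varepsilon\omega_{l-1}).$$

In both cases, $\omega_l\gtrsim1$ after $O(1/\varepsilon)$ steps. At the next step the whole error is $o_P(\sigma)$, so $\omega_{l+1}\to1$ in probability. ∎
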